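\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}
\newtheorem{qu}[tm]{Question}
\newtheorem{defi}[tm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\NE}{\overline{NE}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\spd}{\operatorname{sp}^1}
\newcommand{\spc}{\operatorname{sp}_1}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\fine}{\hspace*{\fill}$\Box$\medskip}

\title{Lefschetz classes and the specialization of extremal rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

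\begin{document}
\maketitle

\begin{abstract}
We prove that, in a smooth projective family of any dimension over a connected
noetherian scheme, the nefness of the canonical bundle and the nef value of a
polarization do not depend on the fiber. We prove that the nef cone is constant
in smooth families of Fano varieties. Over the complex numbers these are theorems
of Wi\'sniewski; in positive and in mixed characteristic they were known in low
dimension. In mixed characteristic we show that every negative extremal ray of
the special fiber is the specialization of an extremal ray of the generic fiber.
For this it is enough that the two fibers be projective, with no polarization in
common. In particular, a smooth projective reduction of a minimal variety is
minimal.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a nonsingular projective variety and let $A$ be an ample divisor on
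it. The {\em nef value} of $(X,A)$ is the least $t\geq 0$ such that $K_X+tA$ is
nef. It vanishes exactly when $X$ is {\em minimal}, i.e. when $K_X$ is nef.
Wi\'sniewski, \cite{w1}, proved that the nef value does not vary in a smooth
polarized family of complex varieties. It follows that minimality is both an open
and a closed condition, and that the Mori cone of a complex Fano manifold is
rigid under deformation, \cite{w3}. The invariance of nefness has recently been
extended to adjoint bundles over a disc by Li-Rao-Wang, \cite{lrw}, and to the
canonical bundle in K\"ahler families by Li-Liu-Rao, \cite{llr}.

\smallskip
To our knowledge, in positive and in mixed characteristic the same statements
have been available only in low dimension. For surfaces, see Katsura-Ueno,
\cite{ku}, $\S 9$, and Bernasconi-Martin-Patakfalvi, \cite{bmp}, $\S 3$. For
families of Fano varieties, Gounelas-Javanpeykar, \cite{gj}, showed that the
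Picard number is constant, and Tanaka, \cite{ta}, $\S 3$, showed that the nef cone
is constant in dimension three. Wi\'sniewski's argument begins by contracting an
extremal ray of the total space, and the classical proof of the Contraction
Theorem rests on vanishing theorems which fail in characteristic $p$.

\smallskip
Here we settle the problem in every dimension and in every characteristic.
Theorem \ref{family} concerns a smooth projective family over a connected
noetherian scheme, a relative simple normal crossing boundary $\Delta$, and a
divisor $N$ which is nef on all fibers. It states that {\em if $K+\Delta+N$ is
nef on one fiber, then it is nef on every fiber}. Nef values and minimality are
thus deformation invariants; see Corollary \ref{nefvalue}. Theorem \ref{fano}
states that {\em the nef cone and the Mori cone are constant in smooth families
of Fano varieties}.

\smallskip
These statements involve only the divisors which extend to the whole family.
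However, the Picard number may go up under reduction modulo $p$, and a smooth
proper model may fail to be projective even if both of its fibers are. Theorem
\ref{lift} deals with this situation: {\em if a smooth projective variety $X_0$ is
the reduction of a smooth projective variety $X$ of characteristic zero, then
every $K$-negative extremal ray of $X_0$ is the specialization of a unique
extremal ray of $X$}. No ample divisor of $X_0$ is required to lift. It follows,
for example, that if a variety over a number field is minimal, then so are all of
its smooth projective reductions, at every prime; see Corollary \ref{arith}.

\medskip
The link between these questions and the Hard Lefschetz Theorem is due to
Wi\'sniewski. If the pull-back of an ample class by a morphism satisfies Hard
Lefschetz, then the morphism is semismall; see \cite{w1}, Lemma 1.1, and
de Cataldo-Migliorini, \cite{dm}, Proposition 2.2.7. In \cite{w2} the extremal
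rays of a complex manifold are divided into two kinds, according to whether or
not Hard Lefschetz fails on the whole orthogonal hyperplane, and we use the same
division. Having no contraction at our disposal, we work with the variety of pairs
of points lying on a rational curve. For K\"ahler manifolds, such an incidence
space is combined with a Hard Lefschetz class in Chen-Rao-Wang, \cite{crw},
$\S 4$; see also \cite{llr}. Proposition \ref{bound} is the $\ell$-adic estimate
that we need, and it suffices for projective families.

\smallskip
In the absence of a relative polarization, the complex arguments transport real
K\"ahler classes from one fiber to another. These classes have no counterpart in
mixed characteristic. We replace them with an algebraicity statement, Theorem
\ref{alg}: in characteristic zero, a hyperplane of $H^2$ on which Hard Lefschetz
fails identically is orthogonal to a linear combination of algebraic curves. Thus
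a ray whose minimal curves cannot be lifted by a dimension count is recorded by
the cohomology ring, and this forces it to come from the generic fiber.

\section{Lefschetz classes and rational curves}
\label{one}

This section is about a single variety. We show that a class satisfying Hard
Lefschetz bounds the dimension of the correspondences which preserve it. We deduce
that such a class can vanish on a minimal rational curve only if the curve has few
deformations. We then study the hyperplanes of $H^2$ which contain no such class.

\medskip
Throughout the section, $X$ is a nonsingular connected projective variety of
dimension $n\geq 1$ over an algebraically closed field $k$. We fix a prime $\ell$
invertible in $k$, write $H^i(-)$ for \'etale cohomology with coefficients in
$\Q_\ell$, and trivialize the Tate twists. A $1$-cycle $Z$ on $X$ defines a linear
form $\cl(Z):\lambda\mapsto\lambda\cdot Z$ on $H^2(X)$.

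We denote by $N^1(X)$ and $N_1(X)$ the real vector spaces of divisors and of
$1$-cycles modulo numerical equivalence, and by $\NE(X)\subseteq N_1(X)$ the
closed cone of curves. By Kleiman's criterion, this cone contains no line and is
dual to the ample cone. In particular, each of its elements is a finite sum of
elements of extremal rays.

\subsection{Correspondences preserving a Lefschetz class}

\begin{defi}
{\rm A class $\lambda\in H^2(X)$ is a {\em Lefschetz class} if multiplication by
$\lambda^r$ is an isomorphism $H^{n-r}(X)\to H^{n+r}(X)$ for $1\leq r\leq n$.}
\end{defi}

This notion depends only on the graded algebra $H^*(X)$. By Deligne, \cite{de},
Th\'eor\`eme 4.1.1, the first Chern class of an ample line bundle is a Lefschetz
class, whatever the characteristic of $k$.

\begin{lm}
\label{neg}
Let $\lambda$ be a Lefschetz class and let $\Phi$ be a linear endomorphism of
$H^*(X)$ of degree $-d<0$ which commutes with multiplication by $\lambda$. Then
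$\Phi=0$.
\end{lm}
\pf By the Lefschetz decomposition, which is a formal consequence of the
definition, $H^*(X)$ is spanned by the classes $\lambda^jv$ with $j\geq 0$,
$v\in H^{n-r}(X)$, $r\geq 0$ and $\lambda^{r+1}v=0$. For such a $v$ we have
$$
\Phi(v)\in H^{n-(r+d)}(X),\qquad \lambda^{r+d}\Phi(v)=\Phi(\lambda^{r+d}v)=0 .
$$
Multiplication by $\lambda^{r+d}$ is injective on $H^{n-(r+d)}(X)$. Hence
$\Phi(v)=0$, and $\Phi(\lambda^jv)=\lambda^j\Phi(v)=0$.
\fine

\begin{pr}
\label{corr}
Let $\lambda$ be a Lefschetz class on $X$. Let $W$ be an irreducible projective
variety and let $a,b:W\to X$ be morphisms such that $a^*\lambda=b^*\lambda$ in
$H^2(W)$.

\noindent
Then the image of $(a,b):W\to X\times X$ has dimension at most $n$.
\end{pr}
\pf Let $w$ be the dimension of the image. We may replace $W$ by an irreducible
closed subvariety of dimension $w$ with the same image. By \cite{dj}, Theorem 4.1,
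this subvariety is the image of a nonsingular projective variety of the same
dimension. We may thus assume that $W$ is nonsingular of dimension $w$.

The endomorphism $\Phi:=b_*a^*$ of $H^*(X)$ has degree $2(n-w)$. By the projection
formula,
$$
\Phi(\lambda x)=b_*(a^*\lambda\cdot a^*x)=b_*(b^*\lambda\cdot a^*x)=\lambda\,\Phi(x).
$$
Suppose that $w>n$. Lemma \ref{neg} gives $\Phi=0$, so that
$\int_W a^*x\cdot b^*y=\int_X\Phi(x)\cdot y=0$ for all $x,y\in H^*(X)$. If $h$ is
an ample class on $X$, the binomial formula yields $\int_W(a^*h+b^*h)^w=0$. This is
absurd: $a^*h+b^*h$ is the pull-back of an ample class on $X\times X$, and $(a,b)$
is generically finite onto its image.
\fine

\begin{rmk}
{\rm If $\lambda$ is pulled back by a morphism $f:X\to Y$ of projective varieties,
we can take for $W$ any component of $X\times_YX$. We get
$\dim X\times_YX\leq n$, i.e. $f$ is semismall. This is the statement of \cite{w1}
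and \cite{dm} recalled in the introduction.}
\end{rmk}

\subsection{The deformations of an unbreakable curve}

By a {\em rational curve} on $X$ we mean an integral curve $C\subseteq X$ whose
normalization is $\PP^1$. We use three facts, all valid in every characteristic.

\medskip
\noindent
(A) {\em The Cone Theorem} (\cite{mo2}, Theorem 1.4; \cite{ko}, III.1.2). Every
extremal ray of $\NE(X)$ on which $K_X$ is negative is spanned by a rational curve
$C$ with $-K_X\cdot C\leq n+1$.

\medskip
\noindent
(B) {\em Bend and break} (\cite{deb}, Proposition 3.2). Let $g:\PP^1\to X$ be
birational onto its image, with $g(0)\neq g(\infty)$. Suppose that the scheme of
morphisms $\PP^1\to X$ which agree with $g$ at $0$ and at $\infty$ has dimension at
least $2$ at $[g]$. Then $g(\PP^1)$ is numerically equivalent to a sum of two or
more rational curves, not necessarily distinct.

\medskip
\noindent
(C) {\em The space of rational curves} (\cite{ko}, II.2, especially 2.2 and
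2.11--2.15). The $1$-cycles with rational components form a closed subset of the
Chow variety of $X$, and the rational curves form an open subset of it. The
normalization ${\rm RatCurves}^n(X)$ of this open subset carries a smooth projective
family with fibers $\PP^1$ and a morphism from this family to $X$, which restricts
on each fiber to the normalization of the corresponding curve. The morphisms which
are birational onto their image form an open subscheme of $\Hom(\PP^1,X)$, whose
normalization maps to ${\rm RatCurves}^n(X)$ by taking images.

\begin{defi}
{\rm A rational curve is {\em unbreakable} if it is not numerically equivalent to a
sum of two or more rational curves, not necessarily distinct.}
\end{defi}

\begin{lm}
\label{exists}
Every $K_X$-negative extremal ray $R$ of $\NE(X)$ is spanned by an unbreakable
rational curve.
\end{lm}
\pf By (A), there are rational curves with class in $R$. Let $C$ be one of least
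degree with respect to an ample divisor. If $C$ were numerically a sum of two or
more rational curves, then these would have class in $R$, by extremality, and
smaller degree.
\fine

\begin{pr}
\label{bound}
Let $C\subseteq X$ be an unbreakable rational curve, with normalization
$g:\PP^1\to X$. Assume that $\lambda\cdot C=0$ for some Lefschetz class $\lambda$.
Then
$$
\dim_{[g]}\Hom(\PP^1,X)\leq n+1 .
$$
\end{pr}
\pf Fix an irreducible component of $\Hom(\PP^1,X)$ through $[g]$, and let $M$ be
its open subset of morphisms which are birational onto their image. The images of
these morphisms are numerically equivalent to $C$, hence unbreakable. Consider
$$
e:M\longrightarrow X\times X,\qquad g'\longmapsto (g'(0),g'(\infty)).
$$
The connected group ${\rm Aut}(\PP^1)$ preserves $M$, so that $g'(0)\neq g'(\infty)$
for a general $g'\in M$. By (B), the fiber of $e$ has dimension at most one at such
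a point. Therefore
$$
\dim M\leq\dim\overline{e(M)}+1 .
$$

Let $T$ be the irreducible component of ${\rm RatCurves}^n(X)$ to which the
normalization of $M$ maps. Every cycle in the closure of the image of $T$ in the
Chow variety has rational components and is numerically equivalent to $C$. Since
$C$ is unbreakable, such a cycle is a single rational curve with multiplicity one.
The image of $T$ is thus closed, and $T$ is projective. Let $p:U\to T$ and
$u:U\to X$ be the family and the morphism of (C).

Let $\kappa\in H^2(U)$ be the class of the relative canonical bundle of $p$. It has
degree $-2$ on the fibers. By proper base change, the morphism
$(1,\kappa):\Q_\ell\oplus\Q_\ell[-2]\to Rp_*\Q_\ell$ is an isomorphism, whence
$$
H^2(U)=p^*H^2(T)\oplus\Q_\ell\,\kappa .
$$
The class $u^*\lambda$ has degree $\lambda\cdot C=0$ on a fiber of $p$. It follows
that $u^*\lambda\in p^*H^2(T)$.

The variety $W:=U\times_TU$ is irreducible and projective. Let $a,b:W\to X$ be the
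two projections to $U$, followed by $u$. Since $u^*\lambda$ comes from $T$, we have
$a^*\lambda=b^*\lambda$. The image of $(a,b)$ contains $e(M)$. By Proposition
\ref{corr}, $\dim\overline{e(M)}\leq n$, and so $\dim M\leq n+1$.
\fine

\subsection{Hyperplanes without Lefschetz classes}

Proposition \ref{bound} says nothing about a curve on which no Lefschetz class
vanishes. We now show that, in characteristic zero, a linear form on $H^2(X)$ with
this property is automatically algebraic. The first lemma is classical.

\begin{lm}
\label{curves}
Assume that $k$ has characteristic zero.

\noindent
a) If $k=\C$, then every element of $H_2(X(\C),\Q)$ which vanishes on
$H^{2,0}\oplus H^{0,2}$ is the class of a $1$-cycle with rational coefficients.

\noindent
b) If a $1$-cycle $Z$ is numerically trivial, then $\cl(Z)=0$.
\end{lm}
\pf Both statements are clear for $n=1$. Let $n\geq2$ and $k=\C$, and let $h$ be an
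ample class. An element as in a) is Poincar\'e dual to a rational class of type
$(n-1,n-1)$. By Hard Lefschetz, this class is $h^{n-2}\delta$ with $\delta$ rational
of type $(1,1)$. By the Lefschetz theorem on $(1,1)$-classes, $\delta$ is the class
of a $\Q$-divisor. This proves a). If $h^{n-2}\delta$ is numerically trivial, then
$h^{n-1}\delta=h^{n-2}\delta^2=0$, and $\delta=0$ by the Hodge Index Theorem. This
proves b) over $\C$. In general, $X$ and $Z$ are defined over an algebraically
closed subfield of $k$ which embeds in $\C$, and neither numerical nor homological
triviality is affected by an extension of algebraically closed fields.
\fine

\begin{tm}
\label{alg}
Assume that $k$ has characteristic zero. Let $\gamma:H^2(X)\to\Q_\ell$ be a non-zero
linear form whose kernel contains no Lefschetz class.

\noindent
Then $\gamma$ is a $\Q_\ell$-linear combination of classes of curves on $X$.
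\end{tm}
\pf An extension of algebraically closed fields changes neither the algebra
$H^*(X)$ nor the span of the classes of curves; for the latter, note that each
component of the Hilbert scheme has a point over the smaller field. We may therefore
assume that $k=\C$, so that $H^*(X)=H^*(X(\C),\Q)\otimes\Q_\ell$.

Choose bases of the spaces $H^i(X(\C),\Q)$ and set
$$
P(\lambda):=\prod_{r=1}^n\det\left(\lambda^r:H^{n-r}\to H^{n+r}\right).
$$
This is a polynomial function on $H^2(X(\C),\Q)$, with rational coefficients. Over
any field containing $\Q$, its zeros are the classes for which Hard Lefschetz fails.
Let $h$ be an ample class, so that $P(h)\neq0$. The polynomial $P$ vanishes on the
kernel of $\gamma$, hence it is divisible by $\gamma$. In particular
$\gamma(h)\neq0$, and we may assume that $\gamma(h)=1$.

Let $\Sigma\subseteq H_2(X(\C),\overline\Q)$ be the set of linear factors $\sigma$
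of $P$ such that $\sigma(h)=1$. It is finite and stable under
${\rm Gal}(\overline\Q/\Q)$. Its span is therefore $B\otimes\overline\Q$ for a
subspace $B\subseteq H_2(X(\C),\Q)$. The polynomial $P$ acquires no new linear factor
over a field containing $\overline\Q$. Applying this to $\overline\Q_\ell$, we find
that $\gamma\in B\otimes\Q_\ell$. It remains to prove that $B$ consists of classes
of $1$-cycles.

For $z\in\C^*$, let $\theta_z$ be the linear map which multiplies $H^{p,q}$ by
$z^{p-q}$. It is an automorphism of the graded algebra $H^*(X(\C),\C)$, so that it
preserves the zero set of $P$ in $H^2(X(\C),\C)$. Moreover $\theta_z(h)=h$. Thus
$\sigma\circ\theta_z\in\Sigma$ for every $\sigma\in\Sigma$. Since $\C^*$ is connected
and $\Sigma$ is finite, $\sigma\circ\theta_z=\sigma$ for all $z$. This means that
$\sigma$ vanishes on $H^{2,0}\oplus H^{0,2}$. The same is then true of every element
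of $B$, and Lemma \ref{curves}.a) applies.
\fine

\section{The specialization of extremal rays}
\label{two}

We turn to families. The basic case is that of a discrete valuation ring, where the
two fibers have the same cohomology algebra. An ample class on the generic fiber is
then a Lefschetz class on the special one, even when it is not nef there. We combine
this remark with Proposition \ref{bound} to show that such a class cannot vanish on a
negative extremal ray; this is Proposition \ref{key}. The theorems on projective
families follow by convexity. The lifting of extremal rays to characteristic zero
requires, in addition, Theorem \ref{alg}.

\subsection{Models and specialization maps}

Let $V$ be a complete discrete valuation ring with uniformizer $\varpi$,
algebraically closed residue field $k$ and fraction field $F$. Fix an algebraic
closure $\overline F$ and a prime $\ell$ invertible in $k$.

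\begin{defi}
{\rm A {\em model} is a smooth and proper algebraic space $\cX$ over $V$ such that
$X_0:=\cX\otimes k$ and $X:=\cX\otimes\overline F$ are connected projective varieties
of dimension $n\geq1$. The model is {\em projective} if $\cX$ is a projective
$V$-scheme.}
\end{defi}

Only projective models are needed in $\S$\ref{proj}. The integral closure of $V$ in a
finite extension of $F$ inside $\overline F$ is a complete discrete valuation ring,
finite over $V$, with residue field $k$. We refer to the corresponding base change as
{\em extending $V$}. It does not change $X_0$ or $X$.

By the proper and smooth base change theorems (\cite{sga}, Expos\'es XII and XVI; for
algebraic spaces see \cite{ar2}, Chapitre VII), the restriction maps
$$
H^*(X_0)\longleftarrow H^*(\cX)\longrightarrow H^*(X)
$$
are isomorphisms of graded algebras. We use them to identify $H^*(X_0)$ with
$H^*(X)$. The identification is not affected by extending $V$, and {\em the two
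fibers have the same Lefschetz classes}.

\begin{lm}
\label{spec}
Let $\cX$ be a model.

\noindent
a) There is an injective linear map $\spd:N^1(X)\to N^1(X_0)$, defined over $\Q$,
which sends ${\cal L}_{|X}$ to ${\cal L}_{|X_0}$ for every line bundle ${\cal L}$
defined on $\cX$ after extending $V$. A rational class and its image have the same
first Chern class.

\noindent
b) Let ${\cal C}$ be a flat projective $V$-scheme of pure relative dimension one and
let $\varphi:{\cal C}\to\cX$ be a $V$-morphism. The $1$-cycles
$\varphi_*[{\cal C}\otimes\overline F]$ and $\varphi_*[{\cal C}\otimes k]$ define the
same linear form on $H^2(X)=H^2(X_0)$.

\noindent
c) For every curve $\Gamma\subseteq X$ there is an effective $1$-cycle $\Gamma_0$ on
$X_0$ with $\cl(\Gamma_0)=\cl(\Gamma)$. In particular, if $\spd(D)$ is nef, then $D$
is nef.
\end{lm}
\pf a) After extending $V$, a given divisor on $X$ is defined over $F$. Its closure is
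a Cartier divisor, because $\cX$ is regular. Thus every line bundle on $X$ is of the
form ${\cal L}_{|X}$. The classes $c_1({\cal L}_{|X})$ and $c_1({\cal L}_{|X_0})$
agree, since both are restrictions of $c_1({\cal L})$. On a nonsingular projective
variety, a line bundle is numerically trivial if and only if its class in $H^2$
vanishes. Hence $\spd$ is well defined and injective.

b) This is the compatibility with base change of the trace morphism of a flat curve,
\cite{sga}, Expos\'e XVIII, 1.1, applied to $\varphi^*\lambda$ for
$\lambda\in H^2(\cX)$.

c) Extend $V$ so that $\Gamma$ is defined over $F$. By Chow's Lemma, \cite{kn}, IV.3.1,
the closure of $\Gamma$ in $\cX$ is the birational image of an integral projective
$V$-scheme ${\cal C}$, to which b) applies. The last assertion follows from
$D\cdot\Gamma=\spd(D)\cdot\Gamma_0$.
\fine

\subsection{Lifting an unbreakable curve}

\begin{pr}
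\label{liftcurve}
Let $\cX$ be a model and let $C\subseteq X_0$ be an unbreakable rational curve with
$K_{X_0}\cdot C<0$. Assume that $\lambda\cdot C=0$ for some Lefschetz class $\lambda$.

\noindent
Then $K_{X_0}\cdot C=-1$ and, after extending $V$, the normalization $g:\PP^1_k\to X_0$
of $C$ is the special fiber of a morphism $\PP^1_V\to\cX$.
\end{pr}
\pf The functor $\Hom_V(\PP^1_V,\cX)$ is an algebraic space, locally of finite type
over $V$ (\cite{ar1}, $\S6$), with special fiber $\Hom(\PP^1_k,X_0)$. Let ${\cal O}$ be
its complete local ring at $[g]$. Since $\cX$ is smooth over $V$, the deformations of
$g$ have tangent space $H^0(g^*T_{X_0})$ and obstructions in $H^1(g^*T_{X_0})$.
Therefore
$$
{\cal O}\simeq V[[x_1,\ldots,x_a]]/(f_1,\ldots,f_b),\qquad
a-b=\chi(g^*T_{X_0})=n-K_{X_0}\cdot C .
$$
See \cite{mo1}, Proposition 3, and \cite{ko}, II.1.7; this computation involves only
the infinitesimal neighborhoods of $X_0$ in $\cX$, which are smooth schemes over the
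rings $V/\varpi^m$. On the other hand, $\dim{\cal O}/\varpi\leq n+1$ by Proposition
\ref{bound}. We obtain
$$
n+2\;\leq\; n+1-K_{X_0}\cdot C\;\leq\;\dim{\cal O}\;\leq\;\dim{\cal O}/\varpi+1\;\leq\;n+2 ,
$$
and equality holds throughout.

Let $y_1,\ldots,y_{n+1}\in{\cal O}$ lift a system of parameters of ${\cal O}/\varpi$.
The ring ${\cal O}/(y_1,\ldots,y_{n+1})$ has positive dimension. It is complete and
its reduction modulo $\varpi$ has finite length, so that it is finite over $V$. It has
therefore a quotient which is a one-dimensional domain, finite over $V$. The
normalization $V'$ of this domain is an extension of $V$, and the local homomorphism
${\cal O}\to V'$ defines the desired morphism.
\fine

\begin{pr}
\label{key}
Let $\cX$ be a model and let $R$ be a $K_{X_0}$-negative extremal ray of $\NE(X_0)$.
If $D\in N^1(X)$ is ample, then $\spd(D)$ does not vanish on $R$.
\end{pr}
\pf By Lemma \ref{exists}, $R$ is spanned by an unbreakable rational curve $C$. The
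classes $D$ with $\spd(D)\cdot C=0$ form a subspace of $N^1(X)$ defined over $\Q$.
Suppose that it meets the ample cone. As this cone is open, the subspace contains the
class of an ample line bundle. After extending $V$, we get a line bundle ${\cal L}$ on
$\cX$ which is ample on $X$ and has degree zero on $C$.

By Deligne's theorem on $X$, the class $c_1({\cal L})$ is a Lefschetz class.
Proposition \ref{liftcurve} provides a lifting $G:\PP^1_V\to\cX$ of the normalization
of $C$. The line bundles $G^*\omega_{\cX/V}$ and $G^*{\cal L}$ have degrees $-1$ and
$0$ on the special fiber, hence on the generic fiber. The generic fiber of $G$ is thus
a non-constant morphism $\PP^1\to X$ on which an ample line bundle has degree zero. This
is a contradiction.
\fine

\subsection{Reduction to the strata of a boundary}

\begin{defi}
{\rm Let $\cX\to S$ be smooth of relative dimension $n$. A {\em relative boundary} is a
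finite sum $\Delta=\sum d_i\Delta_i$, where the $d_i\in[0,1]$ are real numbers and the
$\Delta_i$ are effective Cartier divisors, such that each intersection
$\Delta_I:=\bigcap_{i\in I}\Delta_i$ is either empty or smooth over $S$ of relative
dimension $n-|I|$. We allow $\Delta=0$, and we set $\Delta_\emptyset:=\cX$.}
\end{defi}

We write $K+\Delta$ for $K_{\cX/S}+\Delta$ and for its restriction to any fiber. If
$\cX$ is a model, then the base change theorems in degree zero show that each connected
component of $\Delta_I$ has connected geometric fibers. It is therefore a model, as soon
as its relative dimension is positive.

\begin{lm}
\label{divisor}
Let $Y$ be a nonsingular projective variety, $E\subseteq Y$ a nonsingular divisor and
$R$ an extremal ray of $\NE(Y)$ on which $E$ is negative. Then $R$ is the image of an
extremal ray of $\NE(E')$, for some connected component $E'$ of $E$.
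\end{lm}
\pf Write a generator $z$ of $R$ as the limit of effective real $1$-cycles
$Z'_m+Z''_m$, where $Z'_m$ is supported on $E$ and no component of $Z''_m$ lies in $E$.
These cycles have bounded degree with respect to an ample divisor. After passing to a
subsequence, $Z'_m$ converges to a class $z'\in\bigoplus_{E'}\NE(E')$ and $Z''_m$
converges to a class $z''\in\NE(Y)$ with $E\cdot z''\geq0$. By extremality $z''\in R$,
so that $z''=0$ and $z$ is the image of $z'$. Write $z'$ as a sum of non-zero classes,
each spanning an extremal ray of some $\NE(E')$. Their images in $\NE(Y)$ have positive
degree and, by extremality, lie in $R$.
\fine

\begin{lm}
\label{strata}
Let $\cX$ be a model with a relative boundary $\Delta$ and let $R$ be a
$(K+\Delta)$-negative extremal ray of $\NE(X_0)$.

\noindent
There are a model $\cW\subseteq\cX$, which is a connected component of some $\Delta_I$,
and a $K_{W_0}$-negative extremal ray of $\NE(W_0)$ whose image is $R$.
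\end{lm}
\pf Let $z$ span $R$ and let $I:=\{i\mid\Delta_i\cdot z<0\}$. We apply Lemma
\ref{divisor} once for each $i\in I$, cutting with $\Delta_i$ the variety obtained at
the previous step. We find a connected component $\cW$ of $\Delta_I$ and a class $z'$,
spanning an extremal ray of $\NE(W_0)$, whose image is $z$. In particular $\dim W_0>0$.
By adjunction,
$$
K_{W_0}\cdot z'=(K+\Delta)\cdot z+\sum_{i\in I}(1-d_i)\,\Delta_i\cdot z
-\sum_{i\notin I}d_i\,\Delta_i\cdot z\;\leq\;(K+\Delta)\cdot z\;<\;0 .
$$
\fine

\subsection{Nef values and Fano varieties in the projective case}
\label{proj}

In this section the characteristics of the residue fields are arbitrary.

\begin{tm}
\label{nefray}
Let $\cX$ be a projective model with a relative boundary $\Delta$, and let
$D\in N^1(X)$ be nef. Then $\spd(D)$ is non-negative on every $(K+\Delta)$-negative
extremal ray of $\NE(X_0)$.
\end{tm}
\pf Restriction to a model $\cW\subseteq\cX$ preserves nefness and commutes with
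$\spd$. By Lemma \ref{strata}, we may thus assume that $\Delta=0$. Let $z$ span a
$K_{X_0}$-negative extremal ray and let $A\in N^1(X)$ be the class of a relatively
ample line bundle, so that $\spd(A)\cdot z>0$. If $\spd(D)\cdot z<0$, then
$\spd(D+tA)\cdot z=0$ for some $t>0$. Since $D+tA$ is ample, this contradicts
Proposition \ref{key}.
\fine

\begin{tm}
\label{family}
Let $S$ be a connected noetherian scheme and let $\cX\to S$ be a smooth projective
morphism with connected geometric fibers. Let $\Delta$ be a relative boundary and let
$N\in{\rm Pic}(\cX)\otimes\R$ be nef on every geometric fiber.

\noindent
If $K+\Delta+N$ is nef on one geometric fiber, then it is nef on all of them.
\end{tm}
\pf We may assume that the fibers have positive dimension. Set $L:=K+\Delta+N$. Whether
$L$ is nef on a geometric fiber depends only on the underlying point of $S$. Since $S$ is
connected and has finitely many irreducible components, it is enough to compare the
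generic point $\eta$ of a component with another point $s$ of that component. There are a
complete discrete valuation ring $V$ with algebraically closed residue field and a
morphism $\Spec V\to S$ which sends the generic point to $\eta$ and the closed point to
$s$; see \cite{ega}, II, 7.1.9 and $0_{\rm III}$, 10.3.1. We are reduced to the case of a
projective model.

If $L$ is nef on $X_0$, then it is nef on $X$ by Lemma \ref{spec}.c). If $L$ is not nef
on $X_0$, then it is negative on an extremal ray $R$ of $\NE(X_0)$. As $N$ is nef on
$X_0$, the ray $R$ is $(K+\Delta)$-negative. By Theorem \ref{nefray}, $L$ is not nef
on $X$.
\fine

\begin{cor}
\label{nefvalue}
Let $\cX\to S$ and $\Delta$ be as above and let $A$ be a relatively ample line bundle.
The nef value
$$
\tau(s):=\min\{\,t\geq0\mid K+\Delta+tA\ \mbox{is nef on the geometric fiber over }s\,\}
$$
does not depend on $s\in S$. In particular, if one geometric fiber is minimal, then all
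of them are.
\end{cor}
\pf Apply Theorem \ref{family} to $N=tA$, for every $t\geq0$.
\fine

\begin{tm}
\label{fano}
Let $\cX$ be a projective model whose fibers are Fano varieties. Then
$\spd:N^1(X)\to N^1(X_0)$ is an isomorphism which identifies the nef cones, and its
transpose identifies $\NE(X_0)$ with $\NE(X)$.

\noindent
In a smooth projective family of Fano varieties over a connected noetherian scheme, a
line bundle which is nef (ample, resp.) on one geometric fiber is nef (ample, resp.) on
all of them.
\end{tm}
\pf Fano varieties are rationally chain connected, \cite{ko}, V.2.13. By \cite{gj},
Theorem 1.1, the geometric Picard number is constant in a smooth proper family of
rationally chain connected projective varieties over a connected base. The injective map
$\spd$ is therefore an isomorphism. Every extremal ray of $\NE(X_0)$ is
$K_{X_0}$-negative. By Theorem \ref{nefray}, if $D$ is nef, then so is $\spd(D)$. The
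converse is Lemma \ref{spec}.c). Passing to the duals and to the interiors of the nef
cones, we identify the Mori cones and the ample cones. The case of a general base reduces
to that of a model as in the proof of Theorem \ref{family}.
\fine

\begin{ex}
\label{hirz}
{\rm The negativity of the ray cannot be dropped in Theorem \ref{nefray}. Let ${\cal E}$
be the extension of ${\cal O}(1)$ by ${\cal O}(-1)$ on $\PP^1_V$ whose class is $\varpi$
times a generator of $H^1({\cal O}(-2))$, and let $\cX:=\PP({\cal E})$. Then
$X=\PP^1\times\PP^1$, and $X_0$ is the ruled surface with a section $E$ of square $-2$.
The two rulings of $X$ specialize to the fiber $f$ and to $E+f$. We have
$(E+f)\cdot E=-1$ and $K_{X_0}\cdot E=0$.}
\end{ex}

\begin{rmk}
{\rm Smoothness cannot be dropped either. Totaro, \cite{to}, has shown that the nef cone
may jump in a family of complex $\Q$-factorial terminal Fano varieties.}
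\end{rmk}

\subsection{Lifting extremal rays to characteristic zero}

We now assume that $F$ has characteristic zero, and we no longer assume that the model is
projective. The proof of Theorem \ref{nefray} breaks down at the choice of $A$: a priori,
all the ample classes of $X$ could be negative on a given extremal ray of $X_0$.

\begin{lm}
\label{spcurves}
Let $\cX$ be a model, with $F$ of characteristic zero. The assignment
$\Gamma\mapsto\Gamma_0$ of Lemma \ref{spec}.c) defines an injective linear map
$\spc:N_1(X)\to N_1(X_0)$, defined over $\Q$, such that
$$
\spd(D)\cdot\spc(z)=D\cdot z,\qquad \spc(\NE(X))\subseteq\NE(X_0).
$$
\end{lm}
\pf If $\sum m_j\Gamma_j$ is numerically trivial, then
$\sum m_j\cl(\Gamma_{j,0})=\sum m_j\cl(\Gamma_j)=0$ by Lemma \ref{curves}.b). Hence
$\sum m_j\Gamma_{j,0}$ is numerically trivial, and $\spc$ is well defined. The equality
and the inclusion follow from Lemma \ref{spec}. The equality implies that $\spc$ is
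injective.
\fine

\begin{tm}
\label{lift}
Let $\cX$ be a model, with $F$ of characteristic zero, and let $\Delta$ be a relative
boundary. Let $R_0$ be a $(K+\Delta)$-negative extremal ray of $\NE(X_0)$.

\noindent
There is a unique ray $R\subseteq\NE(X)$ such that $\spc(R)=R_0$. It is extremal and
$(K+\Delta)$-negative, and it is spanned by a rational curve.
\end{tm}
\pf Suppose that $z\in\NE(X)$ is such that $\spc(z)$ spans $R_0$. If $z=z_1+z_2$ with
$z_1,z_2\in\NE(X)$, then $\spc(z_i)\in R_0$, and $z_i$ is a multiple of $z$ because
$\spc$ is injective. Hence $z$ spans an extremal ray, and no other ray maps onto $R_0$.
Moreover, $(K+\Delta)\cdot z=(K+\Delta)\cdot\spc(z)<0$. It is therefore enough to find a
rational curve on $X$ whose specialization spans $R_0$. The map $\spc$ commutes with
push-forward from a model $\cW\subseteq\cX$, so that, by Lemma \ref{strata}, we may assume
that $\Delta=0$. In this case it is enough to find the class $z$, for the Cone Theorem
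on $X$ then provides the rational curve.

Let $C$ be an unbreakable rational curve which spans $R_0$. We distinguish two cases.

\smallskip
\noindent
{\em Case 1: some Lefschetz class vanishes on $C$.} By Proposition \ref{liftcurve}, the
normalization of $C$ lifts to a morphism $G:\PP^1_V\to\cX$. Let $z$ be the class of
$G_*[\PP^1_{\overline F}]$. By Lemma \ref{spec}.b), $\spc(z)=[C]$.

\smallskip
\noindent
{\em Case 2: no Lefschetz class vanishes on $C$.} We regard $\cl(C)$ as a non-zero linear
form on $H^2(X)$. By Theorem \ref{alg}, there are curves $\Gamma_j\subseteq X$ and scalars
$c_j\in\Q_\ell$ such that
$$
\cl(C)=\sum c_j\cl(\Gamma_j)=\sum c_j\cl(\Gamma_{j,0}).
$$
In particular, $M\cdot C=\sum c_j\,(M\cdot\Gamma_{j,0})$ for every line bundle $M$ on $X_0$.
This is a system of linear equations in the $c_j$ with integer coefficients. Having a
solution in $\Q_\ell$, it has one in $\Q$. Hence $[C]=\spc(z)$ for some $z\in N_1(X)$.

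By Proposition \ref{key}, $D\cdot z=\spd(D)\cdot C\neq0$ for every ample class $D$ on $X$.
The ample cone is convex, so that $z$ has constant sign on it. Thus either $z$ or $-z$
belongs to $\NE(X)$. In the second case $-[C]=\spc(-z)$ would belong to $\NE(X_0)$, which
is impossible because $X_0$ is projective. Therefore $z\in\NE(X)$.
\fine

\begin{rmk}
{\rm Theorem \ref{lift} embeds the set of negative extremal rays of $X_0$ into that of $X$.
The two sets may differ. In Example \ref{hirz}, the class $E+f$ is not extremal.}
\end{rmk}

\begin{cor}
\label{proper}
Let $S$ be a connected noetherian scheme whose generic points have characteristic zero.
Theorem \ref{family} holds for every smooth and proper algebraic space $\cX\to S$ whose
geometric fibers are connected and projective.
\end{cor}
\pf The reduction in the proof of Theorem \ref{family} leads to a model with $F$ of
characteristic zero. For such a model, the conclusion of Theorem \ref{nefray} follows from
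Theorem \ref{lift} and Lemma \ref{spcurves}. The rest of the proof is unchanged.
\fine

\begin{cor}
\label{arith}
Let $Y$ be a smooth, projective and geometrically connected variety over a number field.
Let $Y_0$ be the special fiber of a smooth and proper algebraic space, with generic fiber
$Y$, over the local ring of a finite place. Assume that $Y_0$ is projective.

\noindent
Then $K_Y$ is nef if and only if $K_{Y_0}$ is nef.
\end{cor}
\pf This is Corollary \ref{proper} with $\Delta=N=0$.
\fine

\begin{rmk}
{\rm This is special to the canonical bundle and its adjoints. Langer, \cite{la}, has
constructed nef line bundles in characteristic zero whose reductions fail to be nef at
almost all primes.}
\end{rmk}

Our results leave two cases open. In equal characteristic $p$ we have treated only
projective models, since Lemma \ref{curves} and Theorem \ref{alg} use Hodge theory. In
every characteristic we have assumed that the special fiber is projective; over $\C$, see
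\cite{li} for arbitrary smooth limits of canonically polarized threefolds.

\begin{qu}
{\rm Let $\cX$ be a smooth and proper algebraic space over a discrete valuation ring, whose
generic fiber is projective and minimal. Is the canonical bundle of the special fiber always
non-negative on curves?}
\end{qu}

\end{document}
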